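# The sharp energy threshold for the isoperimetric Willmore flow, and finite-time singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rupp proved that the Willmore flow of spheres with prescribed isoperimetric ratio $\sigma$ converges if the initial energy is at most $\min\{4\pi/\sigma,8\pi\}$. We prove convergence up to $8\pi$ for every $\sigma\in(0,1)$, together with a convergence theorem in every genus. We also show that $8\pi$ is optimal for every $\sigma$: there are spheres with energy arbitrarily close to $8\pi$ whose flow becomes singular in finite time. The same proof gives finite-time singularities of the classical Willmore flow.

## 1. Introduction

Let $\Sigma$ be a closed, connected, oriented surface of genus $g$. A smooth immersion $f:\Sigma\to\mathbb R^3$ has unit normal $\nu$, area measure $\mu$, second fundamental form $A$ with trace-free part $A^0$, and mean curvature $H=\operatorname{tr}A$. Put
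$$\mathcal W=\frac14\int H^2d\mu,\qquad \mathcal A=\mu(\Sigma),\qquad \mathcal V=-\frac13\int\langle f,\nu\rangle d\mu,\qquad \mathcal I=36\pi\frac{\mathcal V^2}{\mathcal A^3},$$
$$E=\Delta H+|A^0|^2H,\qquad h=\frac{2\mathcal A}{3\mathcal V}.$$
Rupp's isoperimetric Willmore flow [R], which preserves $\mathcal I$, is
$$\partial_tf=\xi\nu,\qquad \xi=-E+\alpha(H-h),\qquad \alpha=\frac{\int E(H-h)\,d\mu}{\int (H-h)^2d\mu}.\tag{IF}$$
In his notation $\alpha=3\lambda/\mathcal A$. The classical Willmore flow, denoted (WF), is the same equation with $\alpha=0$.

### Previous results

Rupp [R, Theorem 1.2] proved global existence and convergence of (IF) for spheres with $\mathcal I(f_0)=\sigma\in(0,1)$ and
$$\mathcal W(f_0)\le\min\{4\pi/\sigma,\,8\pi\}.$$
He left open the optimality of this bound and the case of higher genus. Rupp, Scharrer and Schlierf [RSS] treated the related flow that fixes area and volume separately, for spheres and tori of revolution. At zero spontaneous curvature their threshold is the same.

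For (WF), Kuwert and Schätzle [KS3] proved convergence of spheres with $\mathcal W\le8\pi$. Mayer and Simonett [MaS] found numerical evidence for finite-time singularities. Blatt [Bl] proved that singularities occur just above $8\pi$, in finite or infinite time. Whether they can occur in finite time is listed as open in [MBS, §1.4], and I know of no later solution.

### New results

Let $m_g$ be the infimum of $\mathcal W$ in genus $g$, and let $\beta_g(\sigma)$ be the infimum under the constraint $\mathcal I=\sigma$. Define
$$\omega_0(\sigma)=8\pi,\qquad \omega_g(\sigma)=\min\{8\pi,\ \beta_0(\sigma)+m_g-4\pi\}\quad(g\ge1).$$

**Theorem A.** *Let $f_0$ have genus $g\ge0$, nonconstant mean curvature, $\mathcal I(f_0)=\sigma\in(0,1)$ and $\mathcal W(f_0)\le\omega_g(\sigma)$. Then the solution of (IF) exists for all time. After reparametrization it converges smoothly to a solution of $E=\alpha(H-h)$ with $\mathcal I=\sigma$. If $g=0$, then $\alpha\ne0$ in the limit.*

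Nonconstant mean curvature is needed to define (IF). It is automatic if $g=0$ or $\mathcal W(f_0)<8\pi$, by the theorems of Hopf and Alexandrov.

**Theorem B.** *For every $\sigma\in(0,1)$ and $\eta>0$ there is a smooth immersed sphere of revolution $f_0$, with $\mathcal I(f_0)=\sigma$ and $\mathcal W(f_0)<8\pi+\eta$, whose maximal solution of (IF) has finite existence time $T$. The area stays between two positive constants, and $\max|A|\to\infty$ as $t\to T$.*

*The same statement holds with (WF) in place of (IF).*

Thus, for spheres and for each $\sigma$, the exact threshold for both global existence and convergence is $8\pi$. The previous bound tends to $4\pi$ as $\sigma\to1$.

For $g\geq1$, the number $\omega_g(\sigma)$ is the compactness threshold for the minimization problem in [KMR]. One has $\beta_g(\sigma)<\omega_g(\sigma)$ by [Sc, MoS, KM], so Theorem A has admissible data for all $g$ and $\sigma$. By (Q7) below, there is $\sigma_0>0$ such that $\omega_g(\sigma)=8\pi$ for all $g$ and all $\sigma\le\sigma_0$. I do not claim that $\omega_g$ is optimal for $g\ge1$.

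### Methods and credit

Theorem A follows the blow-up scheme of [KS1, KS3, R]. The new ingredient is a bound for $\alpha$, obtained by testing the equation with an ambient vector field that is found by compactness. A related compactness argument bounds the denominator of the multipliers in [RSS].

For Theorem B we join two internally tangent spheres by a small catenoid. We show that the force transmitted through the neck has a fixed sign, up to an error controlled by the energy dissipation. We then choose initial data that would need a force of the opposite sign in order to relax.

The fluxes we use are the conservation laws of [Ri, Be]. The role of the sum of the two mean curvatures at a neck is known formally from vesicle theory [F]. The use of a Łojasiewicz inequality near a bubble tree follows Topping's work on the harmonic map flow [T].

## 2. Quoted results

Write $\|\cdot\|$ for the norm of $L^2(\mu)$. Both flows are invariant under change of orientation, rigid motions and the rescaling $f\mapsto\rho^{-1}f(\rho^4t,\cdot)$. They satisfy
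$$\frac{d}{dt}\mathcal W=-\frac12\|\xi\|^2,\qquad \partial_t\,d\mu=-H\xi\,d\mu,\qquad\text{hence}\quad \mathcal A(t)\le C(1+\sqrt t).\tag{2.1}$$
We also use
$$\int|A|^2d\mu=4\mathcal W-8\pi(1-g)\ge8\pi,\qquad h^2\mathcal A=\frac{16\pi}{\mathcal I},\qquad \int(H-h)\langle f,\nu\rangle d\mu=0.$$
By the last identity, $H$ is constant only if $H\equiv h$.

Using open balls, set
$$\kappa(t,\rho)=\sup_{x\in\mathbb R^3}\int_{f(t)^{-1}(B_\rho(x))}|A|^2d\mu.$$
Fix $\Gamma$ such that every ball is covered by $\Gamma$ balls of half the radius. None of the statements quoted from [R] assumes an energy threshold.

**(Q1)** [LY; Si; KS3, Appendix A]. An immersion with $\mathcal W<8\pi$ is embedded. Every closed connected immersed surface satisfies $\operatorname{diam}^2\le C\mathcal A\mathcal W$ and $\mu(f^{-1}(B_\rho))\le C\mathcal W\rho^2$. A compactly supported integral 2-varifold with mean curvature in $L^2$ has density at most $\mathcal W/4\pi$.

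**(Q2)** [R, Proposition 2.2; KS2]. Both flows have unique maximal smooth solutions, provided for (IF) that $\sigma\in(0,1)$ and $H$ is initially nonconstant. For (WF) there is $c>0$ such that $\kappa(t,\rho)\le c$ implies $T-t\ge c\rho^4$.

**(Q3)** [R, Propositions 3.5 and 3.7]. There are $\varepsilon_1\in(0,8\pi)$ and $C_1=C_1(\sigma)$ with the following property. If a solution of (IF) has $\kappa(\cdot,\rho)\le\varepsilon_1$ on $[s,t]$, then
$$\kappa(t,\rho)\le\Gamma\kappa(s,\rho)+C_1\int_s^t(\rho^{-4}+\alpha^2)\kappa(\tau,\rho)\,d\tau.$$
If also $t-s\le\rho^4$ and $\int_s^t\alpha^2\le1$, then $\|\nabla^mA(t)\|_\infty\le C(m,\sigma)(t-s)^{-(m+1)/4}$ for all $m\geq0$.

**(Q4)** [R, Lemmas 2.6 and 5.8]. Let $\hat f$ be stationary for (IF), with ratio $\sigma$ and nonconstant $H$. Suppose a solution with ratio $\sigma$ starts sufficiently $C^5$-close to $\hat f$ and always has energy at least $\mathcal W(\hat f)$. Then it is global and converges smoothly, after reparametrization, to a stationary solution.

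**(Q5)** [KS1, Theorem 4.2]. Proper immersions with uniform local bounds on area and on all $\nabla^mA$ subconverge, smoothly on compact subsets of $\mathbb R^3$ after reparametrization, to a proper immersion.

**(Q6)** [KS3, Lemma 5.1; Br]. Let $\hat\Sigma$ be a noncompact Willmore surface obtained as such a limit of closed surfaces of fixed genus with $\mathcal W\le K<8\pi$. Invert $\hat\Sigma$ about a point outside it and add the image of infinity. The result is a smooth closed Willmore surface $\bar\Sigma$ with
$$\mathcal W(\bar\Sigma)=\mathcal W(\hat\Sigma)+4\pi<8\pi.$$
A Willmore sphere with $\mathcal W\le8\pi$ is round.

**(Q7)** [MN; Sc]. One has $m_g\ge2\pi^2$ for $g\ge1$. The function $\beta_0$ is continuous and tends to $8\pi$ as $\sigma\to0$.

**(Q8)** [W, Theorem 1.2]. Let $\Omega_n$ be smooth domains in a fixed ball whose boundaries have bounded area and bounded $\int|H|$. Along a subsequence, $\Omega_n\to\Omega$ in $L^1$ and $\partial\Omega_n$ converges to an integral varifold. This varifold is the multiplicity-one varifold of the reduced boundary $\partial^*\Omega$ plus twice an integral varifold.

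**(Q9)** [DM, Theorem 1]. A set of finite perimeter and finite volume with constant distributional mean curvature is a finite union of balls of equal radius with disjoint interiors.

## 3. Proof of Theorem A

**Lemma 3.1.** *Let $K<8\pi$ and $\sigma\in(0,1)$. There is $C=C(K,\sigma,g)$ such that, for every immersion with $\mathcal W\le K$ and $\mathcal I=\sigma$, the quantities in (IF) satisfy*
$$\|H-h\|\ge C^{-1},\qquad |\alpha|\le C\big(\|\xi\|+\mathcal A^{-1}\big).\tag{M}$$

*Proof.* Both inequalities are scale invariant. By (Q1) we may assume that $\mathcal A=1$, that the surface bounds a domain in a fixed ball, and that $\nu$ points inward. Then $h=\sqrt{16\pi/\sigma}$.

We claim that there is a compactly supported vector field $X$ on $\mathbb R^3$ with
$$\|X\|_{C^2}\le1,\qquad \int(H-h)\langle X,\nu\rangle d\mu\ge c(K,\sigma)>0.\tag{3.1}$$
Otherwise there are such domains $\Omega_n$ for which, for every $X\in C^2_c$,
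$$\int_{\partial\Omega_n}\operatorname{div}_{\partial\Omega_n}X-h\int_{\Omega_n}\operatorname{div}X\longrightarrow0.$$
Apply (Q8). By lower semicontinuity the limit varifold has $\mathcal W\le K$, so its density is less than $2$. It is therefore $\partial^*\Omega$ with multiplicity one.

Hence $\Omega$ has perimeter $1$, satisfies $36\pi|\Omega|^2=\sigma$, and has constant distributional mean curvature $h$. By (Q9) it is a union of balls. Each contributes $4\pi$ to the energy, so there is just one. This gives $\sigma=1$, a contradiction, and proves (3.1).

The first inequality in (M) follows from (3.1) by Cauchy–Schwarz. The first variation of $\frac12\int H^2d\mu$ in the direction $Y=X\circ f$ is
$$\int E\langle Y,\nu\rangle d\mu=\int\Big(H\langle\Delta Y,\nu\rangle-2HA^{ij}\langle\partial_iY,\partial_jf\rangle+\tfrac12H^2\operatorname{div}_\Sigma X\Big)d\mu.$$
Since $|\Delta Y|\le C(1+|H|)$, its absolute value is at most $C\int(|A|+|A|^2)d\mu\le C$. Testing $\alpha(H-h)=\xi+E$ with $\langle Y,\nu\rangle$ gives $c|\alpha|\le\|\xi\|+C$. ∎

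Put $\varepsilon_2=\varepsilon_1/(4\Gamma^2)$ and $\mathcal W_T=\lim_{t\to T}\mathcal W(f(t))$. In the rest of this section, constants may depend on the solution.

**Lemma 3.2.** *Let $f$ be a maximal solution of (IF) satisfying (M) with a fixed constant. There are $t_0<T$ and $\theta\in(0,1)$ with the following property. If $t\ge t_0$ and $\kappa(t,\rho)\le\varepsilon_2$, then $t^+:=t+\theta\rho^4<T$, $\int_t^{t^+}\alpha^2\le1$, and*
$$\kappa(s',\rho)\le2\Gamma\kappa(s,\rho)\qquad(t\le s\le s'\le t^+).\tag{3.2}$$

*Proof.* Whenever $\kappa(\cdot,\rho)\le\varepsilon_1<8\pi$, the surface lies in no ball of radius $\rho$. Then (Q1) gives
$$\mathcal A\ge c\rho^2.\tag{3.3}$$
Suppose $\kappa(\cdot,\rho)\le\varepsilon_1$ on $[t,t']$, with $t'\le t^+$ and $t'<T$. By (M), (2.1) and (3.3),
$$\int_t^{t'}(\rho^{-4}+\alpha^2)\le C\big(\theta+\mathcal W(f(t_0))-\mathcal W_T\big).$$
Choose $t_0$ and $\theta$ so that the right side is at most $\min\{1,1/(2C_1)\}$. Taking the supremum over $[s,t']$ in (Q3) and absorbing the integral gives (3.2) up to time $t'$. In particular, $\kappa(\cdot,\rho)\le\varepsilon_1/(2\Gamma)$ on $[t,t']$.

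Uniformly on compact subintervals of $[0,T)$, smoothness gives
$$\kappa(t'',\rho)\le\kappa(t',2\rho)+o(1)\le\Gamma\kappa(t',\rho)+o(1)\quad\text{as }|t''-t'|\to0.$$
So the assumed bound, and with it (3.2), propagates to all of $[t,t^+]\cap[0,T)$.

Suppose $T\le t^+$. By (Q3), all $\nabla^mA$ are bounded near $T$. The area is bounded above and below by (2.1) and (3.3). Hence $h$ and $|\alpha|\le\|E\|/\|H-h\|$ are bounded, and so are all $\nabla^m\xi$. Integrating in time as in [KS2, pp. 330–332], $f(t)$ converges smoothly to an immersion $f(T)$. By (M) its mean curvature is nonconstant, so (Q2) extends the flow. This contradicts maximality. ∎

We now prove Theorem A. Either $f_0$ is stationary or the energy drops immediately. To prove convergence we may therefore assume $\mathcal W(f_0)<\omega_g(\sigma)$. Then both lemmas apply.

**Choice of a blow-up.** Let $\rho(t)$ be the largest radius with $\kappa(t,\rho(t))\le\varepsilon_2$. It is bounded below on compact time intervals. By (3.3) and (2.1), $\rho(t)^4\le C(1+t)$. Starting from $t_0$, define
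$$\rho_j=\rho(t_j),\qquad t_{j+1}=t_j+\theta\rho_j^4.$$
Then $t_j\nearrow T$.

If $\rho_{j+1}/\rho_j\to\infty$, then $1+t_{j+1}\le C\rho_j^4$, and so $\rho_{j+1}^4\le C\rho_j^4$, which is absurd. Thus $\rho_{j+1}<M\rho_j$ along a subsequence, for some $M$. For these $j$ and all $s\in[t_j,t_{j+1}]$, covering and (3.2) give
$$\varepsilon_2<\kappa(t_{j+1},M\rho_j)\le C\kappa(t_{j+1},\rho_j)\le C\kappa(s,\rho_j).$$

By (2.1) we can choose $s_j$ in the second half of $[t_j,t_{j+1}]$ with $\rho_j^4\|\xi(s_j)\|^2\to0$. For suitable $x_j$, the immersions $f_j=\rho_j^{-1}(f(s_j)-x_j)$ then satisfy
$$\|\nabla^mA_j\|_\infty\le C_m,\qquad \int_{f_j^{-1}(B_1)}|A_j|^2d\mu_j\ge c,\qquad \mathcal A(f_j)\ge c,\qquad\|\xi_j\|\to0.$$
By (Q1) and (Q5), a subsequence converges to a nonflat proper immersion $\hat f$. By (M), the multipliers $\alpha_j$ are bounded.

**Case 1: the areas $\mathcal A(f_j)$ have a bounded subsequence.** The diameters are then bounded, so the convergence is smooth on $\Sigma$. The limit is stationary, has ratio $\sigma$ and energy $\mathcal W_T$, and has nonconstant $H$ by (M). Apply (Q4) to the rescaled flow starting at $f_j$, for one large $j$. This gives global existence and convergence.

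**Case 2: $\mathcal A(f_j)\to\infty$.** We show that this is impossible. Here $h_j\to0$, and $\alpha_j\to0$ by (M). So the limit is a Willmore surface $\hat\Sigma$. It has no compact component, because $\Sigma$ is connected and the areas diverge.

The surface $\bar\Sigma$ from (Q6) is connected, since its energy is less than $8\pi$. It is not round, since $\hat\Sigma$ is not a plane. Its genus $p$ is therefore at least $1$, and
$$\mathcal W(\hat\Sigma)\ge m_p-4\pi.$$
Since $\bar\Sigma$ is smooth, outside a compact set $\hat\Sigma$ is the graph of a function $u$ over the exterior of a planar disc, with $|D^lu(x)|\le C|x|^{-l}$ for $l=0,1,2$.

Fix a large $R$. Let $D_R\subset\hat\Sigma$ be the compact piece of genus $p$ bounded by the graph over $|x|=2R$. For large $j$, the surface $f_j$ contains a corresponding piece, and corresponding graphs $u_j\to u$ over $R\le|x|\le3R$. Replace that piece by the graph of $\chi(|x|/R)u_j$ over $|x|\le2R$. Here $\chi$ is a fixed smooth cutoff, equal to $0$ on $[0,1]$ and to $1$ near $2$.

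The result is a closed connected immersed surface $f_j'$ of genus $g-p$. In particular $1\le p\le g$, which already excludes $g=0$. For fixed $R$, area and volume change by bounded amounts, so $\mathcal I(f_j')\to\sigma$. The inserted graph has energy at most $CR^{-2}+o(1)$. Hence
$$\mathcal W_T\ge\mathcal W(D_R)-CR^{-2}+\liminf_j\mathcal W(f_j').$$
Let $R\to\infty$ and use (Q7). If $p<g$, we get $\mathcal W_T\ge4\pi^2-4\pi>8\pi$. If $p=g$, we get $\mathcal W_T\ge m_g-4\pi+\beta_0(\sigma)$. Both contradict $\mathcal W_T<\omega_g(\sigma)$.

Finally, if $g=0$ and the limit of the flow had $\alpha=0$, it would be round by (Q6), contrary to $\sigma<1$. This proves Theorem A. ∎

## 4. Spheres of revolution

A sphere of revolution has a profile curve $\gamma=(r,z)$, with $r>0$ except at its two endpoints, the poles. A prime denotes the derivative in arclength $s$. Write
$$\gamma'=(\cos\phi,\sin\phi),\qquad\nu=(-\sin\phi,\cos\phi),\qquad \mathbf e_z=(0,1),$$
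with $\phi=0$ at the first pole. The value of $\phi$ at the last pole is an odd multiple of $\pi$, called the *final angle*. Both flows preserve the symmetry, by uniqueness, and the final angle, by continuity.

Put $k=\frac12(\phi'-r^{-1}\sin\phi)$. Then
$$\phi'=\frac H2+k,\qquad\frac{\sin\phi}r=\frac H2-k,\qquad E=\frac{(rH')'}r+2k^2H,\qquad d\mu=2\pi r\,ds.$$
It follows that
$$(r\sin\phi)'=rH\cos\phi,\qquad(r\cos\phi)'=1-rH\sin\phi,\tag{4.1}$$
$$(\cos\phi)'=rk^2-\tfrac14rH^2,\qquad(r^2k)'=\tfrac12r^2H'.\tag{4.2}$$
Define the fluxes
$$F=r(H'\cos\phi+Hk\sin\phi),\qquad G=r^2(-H'\sin\phi+Hk\cos\phi).$$
Direct computation using (4.2) gives
$$F'=rE\cos\phi,\qquad G'=-(F+r^2E)\sin\phi,\qquad r^2H'=rF\cos\phi-G\sin\phi.\tag{4.3}$$
In particular, for every constant $z_0$,
$$\big(G+(z-z_0)F\big)'=rE\,\langle\gamma-z_0\mathbf e_z,\nu\rangle.\tag{4.4}$$
The functions $F$, $G$ and $r^2k$ vanish at both poles.

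To compare different surfaces, we parametrize profiles by normalized area $a\in[0,1]$, so that $d\mu=\mathcal A\,da$. Set
$$(u,v)=\int_0^1uv\,da,\qquad\operatorname{dist}(f,\tilde f)=|\mathcal A-\tilde{\mathcal A}|+\|\gamma-\tilde\gamma\|_{L^1(0,1)}.$$

**Lemma 4.1.** *Consider spheres of revolution with $\mathcal W\le9\pi$ and area in a fixed compact subset of $(0,\infty)$.*

*(a) For every interval $J\subset[0,1]$, the length of $\gamma|_J$ is at most $C|J|^{1/2}$.*

*(b) A sequence of profiles bounded in $L^1$ has a subsequence converging uniformly to a curve $\gamma_\infty$, with $r_\infty>0$ almost everywhere. Locally on $\{r_\infty>0\}$, it converges in $C^1$ and weakly in $W^{2,2}$. Area and volume converge to those of the limit, and $H_n\rightharpoonup H_\infty$ in $L^2(0,1)$.*

*(c) For a smooth family with normal speed $\xi$, at fixed $a\in(0,1)$,*
$$\partial_t\gamma=\xi\nu-q\,\partial_a\gamma,\qquad|q|\le C\|\xi\|.$$
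*Consequently $\operatorname{dist}(f(t),f(t'))\le C\int_t^{t'}\|\xi\|$.*

*Proof.* (a) If $r\ge|J|^{1/2}$ on $J$, use $ds=\mathcal A\,da/(2\pi r)$. Otherwise $r\le C|J|^{1/2}$ on $J$, because $|\partial_a(r^2)|\le\mathcal A/\pi$. Integrating the second identity in (4.1) then bounds the length by $2\sup_Jr+C\int_J|H|\,da\le C|J|^{1/2}$.

(b) By (a) and Arzelà–Ascoli, the profiles and the areas subconverge. The length bound gives $|\{r_n<\tau\}|\le C\tau$ for all $\tau>0$, so $\{r_\infty=0\}$ is null. Where $r\ge c$, the formulas
$$\partial_a\gamma=\frac{\mathcal A}{2\pi r}(\cos\phi,\sin\phi),\qquad\phi'=H-\frac{\sin\phi}r$$
give a $W^{2,2}$ bound and identify the weak limit of $H_n$. The volume $\mathcal V=-\mathcal A\int_0^1z\cos\phi\,da$ converges by dominated convergence.

(c) Reparametrize the family so that it moves normally. By (2.1), the area coordinate of a moving point has time derivative
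$$q=-\int_0^aH\xi+a\int_0^1H\xi.$$
Now use the chain rule, the length bound and $|\partial_t\mathcal A|\le C\|\xi\|$. ∎

### The model

Fix $\sigma\in(0,1)$. Let $R_1=1$, and let $R_2\in(0,1)$ solve
$$\frac{(1-R_2^3)^2}{(1+R_2^2)^3}=\sigma.$$
The left side decreases strictly from $1$ to $0$, so $R_2$ is unique. Let $S_i$ be the sphere of radius $R_i$ centred at $-R_i\mathbf e_z$. These spheres are internally tangent at the origin.

The model $f_*$ has the profile $\gamma_*$ that runs up $S_1$ to the origin and then down $S_2$. The two arcs correspond to intervals $I_1=(0,a_*)$ and $I_2=(a_*,1)$. On them, $H_*$ takes the values
$$H_1=2,\qquad H_2=-2/R_2,\qquad\text{so that}\quad H_1+H_2<0.$$
The model has energy $8\pi$, volume $\frac{4\pi}3(1-R_2^3)>0$ and ratio $\sigma$. Also
$$h_*=\frac{2(1+R_2^2)}{1-R_2^3}>H_1.$$

Let $\mathcal U_\eta$ be the set of smooth spheres of revolution with
$$\text{final angle }-\pi,\qquad\operatorname{dist}(f,f_*)<\eta,\qquad\mathcal W(f)<8\pi+\eta.$$
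Call a sequence *degenerating* if $f_n\in\mathcal U_{\eta_n}$ with $\eta_n\to0$.

**Lemma 4.2.** *Along a degenerating sequence, $\gamma_n\to\gamma_*$ uniformly and in $W^{1,1}(0,1)$. Moreover $\nu_n\to\nu_*$ and $H_n\to H_*$ in $L^2(0,1)$, and $h_n\to h_*$. For large $n$, $\mathcal W(f_n)\ge8\pi$.*

*Proof.* Use Lemma 4.1(b), and Lemma 4.1(a) near the three zeros of $r_*$. The convergence of $H_n$ is strong because $\limsup\mathcal W(f_n)\le\mathcal W(f_*)$.

Suppose $f_n$ is embedded. Closing its profile along the axis gives a Jordan curve with two right-angled corners. For large $n$ we have $\pi\oint r^2dz=\mathcal V(f_n)>0$. By Green's theorem the curve is then positively oriented, so its total turning is $2\pi$. But its total turning is at most $-\pi+\frac\pi2+\frac\pi2=0$. Hence $f_n$ is not embedded, and (Q1) applies. ∎

## 5. The force through the neck

Fix $\tau>0$ so small that the intervals $[0,\tau]$, $N=[a_*-\tau,a_*+\tau]$ and $[1-\tau,1]$ are disjoint, and the model has $\frac14\int rH^2ds<\frac1{10}$ on each. The *neck radius* of a surface is $\varepsilon=\min_Nr$.

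Let $\mathcal K$ be the space of functions of the form
$$\psi=\langle b_i\mathbf e_z+d_i\gamma_*,\nu_*\rangle\quad\text{on }I_i,\qquad i=1,2.$$
These are the normal speeds of independent vertical translations and dilations of the two spheres. The four real coefficients are determined by $\psi$. Define
$$\Lambda\psi=b_2-b_1.$$
This is the rate of change of the height of the top of $S_2$ above the top of $S_1$.

**Proposition 5.1.** *Take a degenerating sequence and arbitrary real numbers $\alpha_n$, and put $\xi_n=-E_n+\alpha_n(H_n-h_n)$. We omit the index $n$, take $n$ large, and let constants depend on the sequence. Then*
$$|\alpha|\le C(1+\|\xi\|).\tag{5.1}$$
*If $\|\xi\|\to0$, then also*
$$\|E\|+|\alpha|+\sup|r^2k|\le C\|\xi\|,\qquad\varepsilon+(\mathcal W-8\pi)\le C\|\xi\|^2,\tag{5.2}$$
*and every fixed $\psi\in\mathcal K$ with $\Lambda\psi\ge0$ satisfies*
$$(E,\psi)\ge-o(1)\|\xi\|.\tag{5.3}$$

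*Proof.* Put $e=\|E\|$. We have $\varepsilon\to0$, and the minimum is attained at an interior point of $N$ that tends to $a_*$. Measure $s$ from this point, so that $N$ corresponds to $[s_-,s_+]$. At $s=0$ we have $\cos\phi=0$ and $\sin\phi=:\iota\in\{\pm1\}$. Let $z_0,F_0,G_0$ be the values of $z,F,G$ there. Note that $z_0\to0$ and that $r(s_\pm)$ have positive limits.

**Step 1: the shape of the neck.** Put $x=s/\varepsilon$. Since $r\le\varepsilon+|s|$ and $H$ converges strongly in $L^2$, for each fixed $M$ we have
$$\int_{|x|\le M}rH^2ds\to0,\qquad\int_{|x|\le M}r|H|\,ds=o(\varepsilon).$$
As $r\ge\varepsilon$ on $N$, this gives $\varepsilon H\to0$ in $L^2((-1,1),dx)$. By (4.1), $\iota r\sin\phi/\varepsilon\to1$ and $r\cos\phi/\varepsilon\to x$. Therefore, locally uniformly in $x$,
$$\frac r\varepsilon\to\sqrt{1+x^2},\qquad\iota\sin\phi\to\frac1{\sqrt{1+x^2}},\qquad\cos\phi\to\frac x{\sqrt{1+x^2}}.\tag{5.4}$$

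By (4.2) and the choice of $\tau$, $\cos\phi$ cannot decrease by more than $\frac1{10}$ along $N$. Using (5.4) at $x=\pm1$, we get $r'\ge\frac12$ on $[\varepsilon,s_+]$ and $r'\le-\frac12$ on $[s_-,-\varepsilon]$. Thus
$$\tfrac12(\varepsilon+|s|)\le r\le\varepsilon+|s|\quad\text{on }N.\tag{5.5}$$
Similarly, $\cos\phi$ equals $1$ at the first pole and $-1$ at the last. So on $[0,\tau]$ and $[1-\tau,1]$, the function $r$ is at least half the arclength to the corresponding pole.

**Step 2: the fluxes.** Integrate (4.3) and (4.2) from a pole. Since the length is bounded,
$$|F|+|G|+|r^2H'|+|r^2k|\le Ce\quad\text{everywhere}.\tag{5.6}$$
On $N$, integration from $s=0$, Cauchy–Schwarz and (5.5) give
$$F=F_0+O(er),\qquad G=G_0-F_0(z-z_0)+O(er^2).$$
Hence
$$H'=F_0\frac{r'}r+\big(F_0(z-z_0)-G_0\big)\frac{\sin\phi}{r^2}+O(e)\quad\text{on }N.\tag{5.7}$$
In particular, for $|x|\le1$,
$$\partial_x(\varepsilon H)=-G_0\frac{\varepsilon^2\sin\phi}{r^2}+O(\varepsilon e).\tag{5.8}$$
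Multiply by $1-x^2$ and integrate over $(-1,1)$. After integration by parts, the left side tends to zero by Step 1. By (5.4), the resulting coefficient of $G_0$ stays away from zero. Therefore
$$|G_0|\le o(1)+C\varepsilon e.\tag{5.9}$$

**Step 3: the multiplier.** By (4.4) and Lemma 4.2,
$$\int_{s<0}E\langle\gamma-z_0\mathbf e_z,\nu\rangle d\mu=2\pi G_0,$$
$$\int_{s<0}(H-h)\langle\gamma-z_0\mathbf e_z,\nu\rangle d\mu\longrightarrow4\pi(h_*-H_1)\ne0.$$
Testing $\alpha(H-h)=\xi+E$ in this way gives $|\alpha|\le C(\|\xi\|+|G_0|)$. Since $e\le\|\xi\|+C|\alpha|$, we obtain
$$e+|\alpha|\le C(\|\xi\|+|G_0|).\tag{5.10}$$
Together with (5.9), this yields $e+|\alpha|\le C\|\xi\|+o(1)$, and proves (5.1).

From now on assume $\|\xi\|\to0$. Then $e\to0$.

**Step 4: the sign of the force.** By (5.8), (5.9) and Step 1, $\varepsilon H\to0$ uniformly on $|x|\le1$. The definition of $F$ gives
$$F_0=H(0)\big(\tfrac12\iota\varepsilon H(0)-1\big),$$
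so $H(0)=O(e)$.

Put $\ell=\log(1/\varepsilon)$. On $N$ we have $|z-z_0|\le|s|\le2r$. Also $2\pi\int r^{-1}\sin^2\phi\,ds\le\int|A|^2d\mu\le C$. Hence
$$\int_N\frac{|z-z_0||\sin\phi|}{r^2}ds\le2\Big(\int\frac{\sin^2\phi}r\,ds\Big)^{1/2}\Big(\int_N\frac{ds}r\Big)^{1/2}\le C\sqrt\ell.$$
Integrating (5.7) now gives, on $N$,
$$H(s)=F_0\Big(\log\frac{r(s)}\varepsilon+O(\sqrt\ell)\Big)-G_0\int_0^s\frac{\sin\phi}{r^2}+O(e).\tag{5.11}$$
By (5.4), (5.5) and dominated convergence,
$$\iota\varepsilon\int_0^{s_\pm}\frac{\sin\phi}{r^2}ds\longrightarrow\int_0^{\pm\infty}\frac{dx}{(1+x^2)^{3/2}}=\pm1.$$

Near the endpoints of $N$, (5.6) gives $H'\to0$ uniformly. Since $H\to H_*$ in $L^2$, it follows that $H(s_-)\to H_1$ and $H(s_+)\to H_2$. Evaluating (5.11) at these endpoints gives
$$(1+o(1))\,\ell F_0+(1+o(1))\frac{\iota G_0}\varepsilon=H_1+o(1),$$
$$(1+o(1))\,\ell F_0-(1+o(1))\frac{\iota G_0}\varepsilon=H_2+o(1).$$
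We conclude that
$$\ell F_0\to\frac{H_1+H_2}2<0,\qquad G_0=O(\varepsilon).\tag{5.12}$$

In particular, $H$ is bounded on $N$, by (5.11). Moreover $1/\ell\le C|F_0|\le Ce$. As $\varepsilon\ell^2\to0$, this implies
$$\varepsilon=o(e^2),\qquad G_0=o(e).\tag{5.13}$$
Now (5.10) and (5.6) give the first inequality in (5.2), and (5.13) gives the bound for $\varepsilon$.

**Step 5: the energy.** Near either pole, repeat the integration in Step 2, starting at that pole and using the last statement of Step 1. This gives $F=O(er)$ and $G=O(er^2)$. Hence $H'=O(e)$, and $k=O(e)$ by (4.2). Together with (5.6), this shows $|k|\le Ce$ outside $N$.

On $N$, (5.7) and (5.12) give $|(r^2k)'|\le C(er+\varepsilon)$. At $s=0$ we have $r^2k=\frac12\varepsilon^2H(0)-\iota\varepsilon$. Thus
$$|k|\le C(e+\varepsilon r^{-2})\quad\text{on }N.$$
On each of the two arcs of $\{|s|\ge\sqrt\varepsilon\}$, the first identity in (4.2) gives
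$$\frac\pi2\int rH^2ds\le4\pi+2\pi\int rk^2ds.$$
Since $H$ is bounded on $N$, we obtain
$$\mathcal W-8\pi\le2\pi\int_{|s|\ge\sqrt\varepsilon}rk^2ds+\frac\pi2\int_{|s|\le\sqrt\varepsilon}rH^2ds\le C\Big(e^2+\varepsilon^2\int_{\sqrt\varepsilon}^\infty\frac{ds}{s^3}+\varepsilon\Big)\le Ce^2.$$
This completes (5.2).

**Step 6: testing with $\mathcal K$.** Define $\tilde\psi=\langle b_i\mathbf e_z+d_i(\gamma-z_0\mathbf e_z),\nu\rangle$, with $i=1$ for $s<0$ and $i=2$ for $s>0$. By Lemma 4.2, $\tilde\psi\to\psi$ in $L^2(0,1)$. By (4.3) and (4.4),
$$\int E\tilde\psi\,d\mu=-2\pi F_0\,\Lambda\psi+2\pi(d_1-d_2)G_0.$$
The first term is nonnegative by (5.12), and the second is $o(e)$ by (5.13). Replacing $\tilde\psi$ by $\psi$ costs another $o(e)$. This proves (5.3). ∎

## 6. Proof of Theorem B

Fix one of the two flows.

### 6.1. An almost monotone quantity

Put $w=H_*-h_*$. The first variation of $\mathcal I$ at the model, for a normal speed $u$, is $3\sigma(w,u)$. Set
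$$\mathcal K'=\mathcal K\cap w^\perp\ \text{ for (IF)},\qquad\mathcal K'=\mathcal K\ \text{ for (WF)}.$$
Let $\psi\in\mathcal K'$ be the element with $(\psi,u)=\Lambda u$ for all $u\in\mathcal K'$. Then $\Lambda\psi=(\psi,\psi)\ge0$.

The function $\zeta=1_{I_2}\langle\mathbf e_z,\nu_*\rangle$ satisfies $(w,\zeta)=0$ and $(\psi,\zeta)=\Lambda\zeta=1$. Since $w\ne0$, the functions $\psi$ and $w$ are linearly independent.

Define
$$P(f)=\big(\psi,\langle\gamma-\gamma_*,\nu_*\rangle\big).$$
For any smooth family in $\mathcal U_\eta$ with normal speed $\xi$, Lemma 4.1(c) gives
$$\frac{dP}{dt}=\int_0^1\psi\,\big(\xi\langle\nu,\nu_*\rangle-q\langle\partial_a\gamma,\nu_*\rangle\big)\,da.$$
Since $\partial_a\gamma_*\perp\nu_*$, Lemma 4.2 shows that
$$\Big|\frac{dP}{dt}-(\xi,\psi)\Big|\le o(1)\|\xi\|\qquad\text{uniformly as }\eta\to0.\tag{6.1}$$

Now let $\xi$ be the speed of the chosen flow. There are $\eta_0>0$ and $C$ such that, on $\mathcal U_{\eta_0}$, the estimates (M) hold and
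$$0\le\mathcal W-8\pi\le C\|\xi\|^2,\tag{6.2}$$
$$\varepsilon+\sup|r^2k|\le C\|\xi\|\quad\text{if }\|\xi\|\le\eta_0.\tag{6.3}$$
Indeed, the upper bound in (6.2) holds with $C=1/\eta_0$ whenever $\|\xi\|\ge\eta_0$. If any of the remaining assertions failed for $\eta_0=1/n$ and $C=n$, for infinitely many $n$, we would obtain a degenerating sequence contradicting Lemma 4.2 or Proposition 5.1.

Along a degenerating sequence with $\|\xi\|\to0$, Proposition 5.1 gives
$$(\xi,\psi)=-(E,\psi)+\alpha(H-h,\psi)\le o(1)\|\xi\|.$$
Here we used that either $\alpha=0$, or $(H-h,\psi)\to(w,\psi)=0$ and $|\alpha|\le C\|\xi\|$. So for every $\theta>0$ there is $\eta(\theta)>0$ such that $(\xi,\psi)\le\theta\|\xi\|$ whenever $f\in\mathcal U_{\eta(\theta)}$ and $\|\xi\|\le\eta(\theta)$. For larger $\|\xi\|$ we use Cauchy–Schwarz. Altogether,
$$(\xi,\psi)\le\theta\|\xi\|+C_\theta\|\xi\|^2\quad\text{on }\mathcal U_{\eta(\theta)}.\tag{6.4}$$

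### 6.2. Initial data

From now on, constants are independent of the small parameter $\delta>0$, and $o(\cdot)$ refers to $\delta\to0$. We construct smooth spheres $f_0$ with final angle $-\pi$ such that
$$\mathcal I(f_0)=\sigma,\qquad\operatorname{dist}(f_0,f_*)\le C\delta,\qquad\mathcal W(f_0)\le8\pi+C\delta^2,\qquad P(f_0)=-\delta+o(\delta).\tag{6.5}$$

First we insert a neck. Near the origin, $S_i$ is the graph of $z_i(r)=\sqrt{R_i^2-r^2}-R_i$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\rho$, replace these two graphs over $r\le2\rho$ by
$$z=(-1)^i\chi(r/\rho)\,\rho^3\operatorname{arcosh}(r/\rho^3)+\big(1-\chi(r/\rho)\big)z_i(r),\qquad\rho^3\le r\le2\rho.$$
The two new graphs join smoothly at the waist of a catenoid. Call the resulting immersed sphere $f^\rho$.

Along its profile, $\phi$ goes from $0$ to nearly $\pi$ on $S_1$, back through $\pi/2$ to nearly $0$ on the neck, and then to $-\pi$ on $S_2$. The catenoid is minimal, and the transition annuli have bounded curvature and area $O(\rho^2)$. So, as $\rho\to0$, we have $\operatorname{dist}(f^\rho,f_*)\to0$, and the energy and volume tend to those of $f_*$. Choose $\rho\le\delta$ so small that these three errors are at most $\delta^2$.

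Since $\psi$ and $w$ are independent, we can fix $u,v\in C_c^\infty(I_1\cup I_2)$, independent of $\delta$, with
$$(u,\psi)=-1,\qquad(u,w)=0,\qquad(v,w)=1.$$
Regard them as functions on the two spheres. For small $\delta$ they vanish near the modified region. Let $f_{x,y}$ be $f^\rho$ displaced by $(xu+yv)\nu_*$.

This displacement changes area, volume and energy by the same amounts as it does for the model. Round spheres are critical for $\mathcal W$, so
$$\mathcal W(f_{x,y})=8\pi+O(x^2+y^2+\delta^2),\qquad\mathcal I(f_{x,y})=\sigma+3\sigma y+O(x^2+y^2+\delta^2).$$
The intermediate value theorem gives $y=O(\delta^2)$ with $\mathcal I(f_{\delta,y})=\sigma$. Put $f_0=f_{\delta,y}$.

Along the path $f_{t\delta,ty}$, $0\le t\le1$, the area coordinate of a point outside the modified region differs from its value in the model by $o(1)$. So the normal speed, as a function of $a$, is $\delta u+o(\delta)$ uniformly. Lemma 4.1(c) shows that the path lies in $\mathcal U_{C\delta}$. Since $P(f^\rho)=O(\delta^2)$, (6.1) gives $P(f_0)=-\delta+o(\delta)$. This proves (6.5).

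### 6.3. The flow stays near the model

Let $f(t)$, $0\le t<T$, be the maximal solution starting at $f_0$. While it lies in $\mathcal U_{\eta_0}$ and $\mathcal W>8\pi$, (2.1) and (6.2) give
$$-\frac d{dt}\sqrt{\mathcal W-8\pi}=\frac{\|\xi\|^2}{4\sqrt{\mathcal W-8\pi}}\ge c\|\xi\|.$$
If the energy reaches $8\pi$ in $\mathcal U_{\eta_0}$, it cannot decrease further, so $\xi=0$ afterwards. In either case, as long as the flow remains in $\mathcal U_{\eta_0}$,
$$\int_0^t\|\xi\|\le C\delta,\qquad\int_0^t\|\xi\|^2\le C\delta^2.\tag{6.6}$$
By Lemma 4.1(c), $f(t)\in\mathcal U_{C\delta}$ during this time. For small $\delta$ the flow therefore never leaves $\mathcal U_{\eta_0}$, and these estimates hold for all $t<T$. In particular, the area stays between positive constants.

Combining (6.1) with (6.4)–(6.6), we get, for fixed $\theta$ and small $\delta$,
$$P(f(t))\le-\delta+C\theta\delta+CC_\theta\delta^2+o(\delta).$$
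Choose first $\theta$ and then $\delta$ small. This gives
$$P(f(t))\le-\delta/2\qquad\text{for all }t<T.\tag{6.7}$$

### 6.4. The existence time is finite

Suppose that $T=\infty$ for a sequence of values $\delta\to0$. For each such $\delta$, choose $t_j\to\infty$ with $\|\xi(t_j)\|\to0$. By Lemma 4.1(b), the profiles subconverge to a curve $\gamma_\infty$, depending on $\delta$, with
$$\|\gamma_\infty-\gamma_*\|_{L^1}\le C\delta,\qquad P(\gamma_\infty)\le-\delta/2.\tag{6.8}$$

By (6.3), $r_\infty$ has a zero in $N$, and $k=0$ on $\{r_\infty>0\}$. On each component of this set, $(r^{-1}\sin\phi)'=2kr^{-1}\cos\phi=0$. Thus $\phi'=r^{-1}\sin\phi$ is constant. The constant is nonzero, because $r$ tends to $0$ at both ends. Each component therefore generates a complete round sphere.

Each such sphere has energy $4\pi$, so there are at most two, by lower semicontinuity. As $r_\infty>0$ almost everywhere, there are exactly two components, $(0,a_\infty)$ and $(a_\infty,1)$.

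By (6.8) and the Hölder bound in Lemma 4.1(a), $\gamma_\infty\to\gamma_*$ uniformly as $\delta\to0$. Hence $\gamma_\infty$ is the profile of the tangent pair
$$(1+d_i)S_i+b\,\mathbf e_z,\qquad i=1,2,$$
traversed in the same way as the model. Here $p=(b,d_1,d_2)\to0$ and $|a_\infty-a_*|\le C|p|$.

Let $U_p\in\mathcal K$ have coefficients $b_1=b_2=b$ and $d_1,d_2$. Then
$$\Lambda U_p=0,\qquad\|U_p\|_{L^1}\ge c|p|.$$
We claim that $U_p\in\mathcal K'$. For (WF) there is nothing to prove. For (IF), the limit has ratio $\sigma$, which determines the ratio of its radii. Hence $d_1=d_2$, and $U_p$ is the normal speed of a similarity. Since $\mathcal I$ is invariant under similarities, $(w,U_p)=0$. In both cases, therefore,
$$(\psi,U_p)=\Lambda U_p=0.\tag{6.9}$$

If $a\in I_i$ does not lie between $a_*$ and $a_\infty$, write $\gamma_\infty(a)=(1+d_i)Y+b\,\mathbf e_z$ with $Y\in S_i$. Both $Y$ and $\gamma_*(a)$ lie on $S_i$, so
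$$|\langle Y-\gamma_*,\nu_*\rangle|=\frac{|Y-\gamma_*|^2}{2R_i}.$$
Consequently, at such points,
$$\langle\gamma_\infty-\gamma_*,\nu_*\rangle=U_p+O\big(|\gamma_\infty-\gamma_*|^2+|p|^2\big).$$
The remaining interval has length $O(|p|)$, and there both $\gamma_\infty-\gamma_*$ and $U_p$ are $o(1)$. With (6.8) and uniform convergence, this gives
$$\big\|\langle\gamma_\infty-\gamma_*,\nu_*\rangle-U_p\big\|_{L^1}=o(\delta+|p|).$$

It follows that $c|p|\le C\delta+o(|p|)$, so $|p|=O(\delta)$. By (6.9),
$$P(\gamma_\infty)=(\psi,U_p)+o(\delta)=o(\delta).$$
This contradicts (6.8). Hence $T<\infty$ for all sufficiently small $\delta$.

Finally, (M) holds along the flow. Lemma 3.2 for (IF), and (Q2) for (WF), give $\kappa(t,C(T-t)^{1/4})\ge c$ for $t$ near $T$, with constants that may depend on the solution. By the local area bound in (Q1),
$$\max|A(t)|\ge c\,(T-t)^{-1/4}.$$
Since $\mathcal W(f_0)\to8\pi$ as $\delta\to0$, Theorem B follows. ∎
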